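\documentclass[reqno,11pt]{amsart}
\usepackage[top=2.0cm,bottom=2.0cm,left=3cm,right=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\R{\mathbb{R}}
\def\d{\mathrm{d}}
\def\eps{\varepsilon}
\def\Lb{\underline{L}}
\def\Fb{\underline{F}}
\def\Gb{\underline{G}}
\def\Ab{\underline{A}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\sG{\mathsf{G}}
\def\sH{\mathsf{H}}

\begin{document}
\title[Einstein-aether model]{On nonlinear instability of Minkowski space in the Einstein-aether model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Einstein-aether model couples general relativity to a unit timelike vector field. For couplings whose three squared wave speeds are positive and finite, we prove three results: 1, every smooth initial data set has a unique maximal development; 2, small spherically symmetric data whose radiation field satisfies a sign condition produce a curvature singularity, which reaches arbitrarily distant observers in finite proper time; 3, if $c_{123}\neq c_{14}(1+c_2)$, then Minkowski space is nonlinearly unstable: arbitrarily small asymptotically flat perturbations have geodesically incomplete maximal developments. Thus the stability theorem of Christodoulou and Klainerman fails for generic couplings, however small. The proof uses unconstrained systems whose solutions inherit the constraints from the data. In spherical symmetry the unconstrained system remains regular through the singularity.
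\end{abstract}

\maketitle

\section{Introduction}

The Einstein-aether model was introduced in its present form by Jacobson and Mattingly \cite{JM01}. It is a standard framework for testing Lorentz invariance in gravity; see the survey \cite{Ja08}. The unknowns are a metric $g$ of signature $(-+++)$ on a four-manifold and a vector field $u$, the aether, with $g(u,u)=-1$. The Lagrangian is
\begin{equation}\label{Lag}
\mathcal L=R-c_1\nabla_iu_j\nabla^iu^j-c_2(\nabla_iu^i)^2-c_3\nabla_iu_j\nabla^ju^i+c_4\,g(\nabla_uu,\nabla_uu)\,.
\end{equation}
The aether terms are the relativistic counterpart of the Oseen-Frank energy of a liquid crystal. We write $c_{13}=c_1+c_3$, $c_{14}=c_1+c_4$ and $c_{123}=c_1+c_2+c_3$.

Define $\mathcal E^{ij}$ and $\mathcal A_j$ by $\delta\int\mathcal L\,\d\mathrm{vol}_g=\int(\mathcal E^{ij}\delta g_{ij}+2\mathcal A_j\delta u^j)\,\d\mathrm{vol}_g$ for arbitrary compactly supported variations. The field equations are
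\begin{equation}\label{EA}
\mathcal E^{ij}+\Lambda u^iu^j=0\,,\qquad \mathcal A_j+\Lambda u_j=0\,,\qquad g(u,u)=-1\,,
\end{equation}
where $\Lambda$ is the Lagrangian multiplier. Contraction with $u$ gives $\Lambda=u^l\mathcal A_l$. We therefore put
$$E^{ij}=\mathcal E^{ij}+(u^l\mathcal A_l)u^iu^j\,,\qquad E_j=\mathcal A_j+(u^l\mathcal A_l)u_j\,.$$
For every pair with $g(u,u)=-1$, diffeomorphism invariance of the action gives
\begin{equation}\label{Noether}
\nabla_i(E^i{}_j-u^iE_j)=E_i\nabla_ju^i\,.
\end{equation}

Minkowski space with a constant aether solves \eqref{EA}. By \cite{JM04}, the equations linearized at this solution have, modulo gauge, one plane wave mode of spin 0, two of spin 1 and two of spin 2. Their squared speeds relative to $u$ are
\begin{equation}\label{speeds}
s_0^2=\frac{c_{123}(2-c_{14})}{c_{14}(1-c_{13})(2+c_{13}+3c_2)}\,,\quad
s_1^2=\frac{2c_1-c_1^2+c_3^2}{2c_{14}(1-c_{13})}\,,\quad
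s_2^2=\frac1{1-c_{13}}\,.
\end{equation}
Our standing assumption is that the denominators do not vanish and that
\begin{equation}\label{hyp}
s_0^2>0\,,\quad s_1^2>0\,,\quad s_2^2>0\,.
\end{equation}
For $s>0$ let $g_s$ be the metric with inverse $g_s^{ij}=g^{ij}+(1-s^{-2})u^iu^j$. Its null cone has speed $s$ relative to $u$. Put $s_*=\max\{1,s_0,s_1,s_2\}$.

An \emph{initial data set} on a three-manifold $\Sigma$ is the smooth 1-jet, along $\Sigma=\{t=0\}\subset\R\times\Sigma$, of a pair $(g,u)$ with $g(u,u)=-1$, such that $\Sigma$ is spacelike for $g_{s_*}$ and
\begin{equation}\label{constraints}
(E^i{}_j-u^iE_j)\,\partial_it=0\quad\text{on }\Sigma\,.
\end{equation}
By \eqref{Noether} these four equations contain no second time derivatives. A \emph{development} is a smooth solution of \eqref{EA} which contains $\Sigma$ as a Cauchy hypersurface for $g_{s_*}$ and induces the given jet under some identification of a neighbourhood of $\Sigma$.

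\subsection{$c_i=0$, Einstein vacuum equations}
When all couplings vanish, $g$ solves the Einstein vacuum equations. Local well-posedness is due to Choquet-Bruhat \cite{CB52}, and the maximal development to Choquet-Bruhat and Geroch \cite{CBG}. Christodoulou and Klainerman \cite{CK} proved that small asymptotically flat data have geodesically complete developments. Lindblad and Rodnianski \cite{LR} gave a second proof in wave coordinates.

\subsection{$s_0,s_1,s_2>0$, Einstein-aether model}
Sarbach, Barausse and Preciado-L\'opez \cite{SBP} found a frame formulation of \eqref{EA} which is strongly hyperbolic under suitable conditions on the couplings. Linear stability of flat space was debated in \cite{CDGT,DJ}, and positivity of energy was studied in \cite{El,GJ}. These works identify an open set of couplings for which all linear modes have real frequency and positive energy.

Spherical collapse has been simulated by Garfinkle, Eling and Jacobson \cite{GEJ}, who saw signs of a singularity at finite area for strong fields and large couplings. Akhoury, Garfinkle and Gupta \cite{AGG} revisited those simulations. They found sharp features and temporary anti-trapped surfaces, followed by dispersal. For a recent study of collapse and the spin-0 mode see \cite{AVB}. Shocks are known in the degenerate Maxwell-like case, where $s_0=0$; see \cite[Section 8]{Ja08}. To our knowledge, the nonlinear stability of Minkowski space under \eqref{hyp} has remained open. We answer this question in the negative for all couplings outside one hypersurface.

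Section 2 adapts an idea of Jiang and Luo \cite{JL} for the Ericksen-Leslie system with inertia. They drop the unit constraint from the equations and prescribe the multiplier by a formula. The defect of the constraint then solves a homogeneous linear equation, so the constraint is needed only at the initial time. We use this principle, after normalizing the aether, to handle the constraint $g(u,u)=-1$ in the general Cauchy problem. In spherical symmetry a similar propagation of constraints lets us replace an overdetermined system by a determined one, which has global solutions even when the spacetime becomes singular.

The singularity also has a counterpart in liquid crystals. Outgoing spin-0 waves steepen like solutions of the Hunter-Saxton equation \cite{HS} and of the variational wave equation \cite{GHZ}. Blow-up of small waves at exponentially large times, governed by the radiation field, goes back to John \cite{Jo} and H\"ormander \cite{Ho}; see also \cite{DY}. Our use of characteristic coordinates follows Bressan and Zheng \cite{BZ}, and the square root of the Jacobian was used for the Hunter-Saxton equation by Lenells \cite{Len}. The gauge in Section 2 is the modified harmonic gauge of Kov\'acs and Reall \cite{KR}.

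\subsection{Main results.}
Set
\begin{equation}\label{const1}
\lambda=\frac{1+c_2}{1-c_{13}}\,,\quad \mu=\lambda-1\,,\quad \nu=\frac{\mu}{c_{14}}\,,\quad
\gamma=\frac{\nu-\lambda}2=\frac{c_{123}-c_{14}(1+c_2)}{2c_{14}(1-c_{13})}\,.
\end{equation}
By \eqref{hyp}, $\mu\neq0$ and $\nu\neq0$.

By \emph{spherical data} we mean an $O(3)$-invariant initial data set on $\R^3$ with $u$ normal to $\Sigma$. Such data are described by four functions $r,\kappa,k,a$ of the distance $x$ from the centre. The metric of $\Sigma$ is $\d x^2+r^2\d\Omega^2$. The second fundamental form $\nabla u|_{T\Sigma}$ has radial eigenvalue $s_0\kappa$ and angular eigenvalue $s_0k$, and $\nabla_uu=a\,\partial_x$. Put $K=\kappa+2k$ and $b=a/\nu$. We define the size of the data in $\{x\ge x_0\}$ and their radiation field by
\begin{align}
\mathcal N&=\sup_{x\ge x_0}\Big\{\big|\tfrac rx-1\big|+x|r'-1|+x^2\big(|\kappa|+|k|+|a|\big)\Big\}\,,\label{norm}\\
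\Psi(x)&=\frac12\Big(x\big(K(x)-b(x)\big)+\int_x^\infty b\Big)\,.\label{Psi}
\end{align}
In a spherically symmetric solution, $e_1$ denotes the outward radial unit vector orthogonal to $u$.

\begin{theorem}\label{Main}
Assume \eqref{hyp}.

(I). Every initial data set has a maximal development, into which all its developments embed. It is unique up to an isometry preserving $u$ and the data.

(II). For each $x_0>0$ there are $\eps_0,C_1>0$ with the following property. Consider spherical data with $\mathcal N\le\eps\le\eps_0$ and
\begin{equation}\label{sign}
\gamma\Psi(x_1)>C_1\eps^2/x_1\quad\text{for some }x_1>x_0\,.
\end{equation}
The data in $\{x\ge x_0\}$ generate a smooth spherically symmetric solution of \eqref{EA} which becomes singular in the following sense. There is $\rho_*$ such that, for each $\vartheta\in[-1,1]$ with $\vartheta<s_0$, every integral curve of $u+\vartheta e_1$ starting from $x\geq\rho_*$ ends after finite proper time, or finite affine parameter if $\vartheta=\pm1$. At its end $r$ has a positive limit, while $|\nabla_iu^i|$ and the absolute value of the sectional curvature of $g$ on the planes tangent to the spheres tend to infinity.

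In the maximal development of the data, the curves with these starting points and directions also have finite proper time or affine parameter to the future. In particular, every development, symmetric or not, is future null geodesically incomplete.

(III). Assume $c_{123}\neq c_{14}(1+c_2)$. Let $K_0,b_0\in C_c^\infty((0,\infty))$ be not both zero. For all small $\eps>0$ there are spherical data, trivial near the centre, with $K=\eps K_0$ and $b=\eps b_0$. In Cartesian coordinates of radius $r$, their metric $\bar g$, second fundamental form $\bar k$ and acceleration satisfy
\begin{equation}\label{AF}
(1+r)^{1+j}|\partial^j(\bar g-\delta)|+(1+r)^{3+j}\big(|\partial^j\bar k|+|\partial^j\nabla_uu|\big)\le C_j\eps\qquad(j\ge0)\,.
\end{equation}
The conclusions of (II) hold for these data in at least one time direction, and in both if $K_0=0$.

Moreover, let $\Psi_0$ be the radiation field of $(K_0,b_0)$. If $\gamma\Psi_0(x_1)>0$, then in the solution of (II) the outgoing spin-0 ray from $x_1$ ends at a singular sphere whose area radius $r_\eps$ satisfies
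\begin{equation}\label{radius}
\lim_{\eps\to0}\eps\log r_\eps=\frac1{\gamma\Psi_0(x_1)}\,.
\end{equation}
\end{theorem}

\begin{remark}
The family $c_{13}=0$, $c_2=c_{14}/(1-2c_{14})$ with small $c_{14}>0$ is compatible with the observational bounds discussed in \cite{SBP}. It has $s_0=s_2=1$ and $\gamma=c_2/2\neq0$, so Part (III) applies whenever $s_1^2>0$. A spherically symmetric aether is hypersurface orthogonal. By \cite{Ja10}, our singular solutions therefore also solve the low energy equations of Ho\v rava gravity.
\end{remark}

\begin{remark}
If $\gamma=0$, we show that small spherical data produce no singularity in the spin-0 domain of dependence of $\{x\ge x_0\}$. Full stability in that case is not decided here. We make no estimate near the centre, so \eqref{radius} locates a singularity but is not a lower bound for the life span of the whole spacetime.
\end{remark}

Section 2 treats the multiplier and the unit constraint. In Section 3 we solve the general unconstrained system locally and derive the spherically symmetric one. Section 4 contains the global estimate for the latter. Theorem \ref{Main} is proved in Section 5.

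\section{Lagrangian multiplier $\Lambda$ and constraint $g(u,u)=-1$}

Our unknowns are now a metric $g$ and a timelike vector field $v$ of arbitrary length. Put
$$u=\frac{v}{\sqrt{-g(v,v)}}\,,\qquad h=g(v,v)+1\,.$$
The tensors $\mathcal E,\mathcal A,E$ and $g_s$ are always evaluated at $(g,u)$. This keeps the characteristic speeds independent of $h$.

Fix $0<\hat s<\tilde s<\min\{s_0,s_1,s_2\}$ and write $\hat g=g_{\hat s}$, $\tilde g=g_{\tilde s}$. Fix also a torsion-free connection $\mathring\Gamma$ on $\R\times\Sigma$, and set
$$H^l=\tilde g^{ij}\big(\Gamma^l_{ij}-\mathring\Gamma^l_{ij}\big)\,,\qquad
\mathcal G^{ij}=\hat g^{il}\nabla_lH^j+\hat g^{jl}\nabla_lH^i-\hat g^{ij}\nabla_lH^l\,.$$
Here $\nabla$ and $\Gamma$ belong to $g$. The unconstrained system is
\begin{equation}\label{red}
E^{ij}+\mathcal G^{ij}=0\,,\qquad \mathcal A_j+\Lambda u_j=0\,,\qquad\text{where}\quad \Lambda:=u^l\mathcal A_l+\tilde g^{il}\nabla_i\nabla_lh\,.
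\end{equation}
It consists of fourteen equations for fourteen unknowns.

\begin{lemma}\label{L-mult}
A solution of \eqref{EA} with $H=0$ solves \eqref{red}, with $v=u$. Conversely, let $(g,v)$ be a smooth solution of \eqref{red} whose 1-jet on $\Sigma$ is an initial data set with $H|_\Sigma=0$. Then $h=0$ and $H=0$ near $\Sigma$, and $(g,v)$ solves \eqref{EA} there.
\end{lemma}

\begin{proof}
The first assertion is immediate. For the second, contract the aether equation in \eqref{red} with $u^j$. This gives $\tilde g^{il}\nabla_i\nabla_lh=0$. Since $h$ and $\d h$ vanish on $\Sigma$, which is spacelike for $\tilde g$, we get $h=0$ near $\Sigma$. Hence $v=u$ and $E_j=0$.

Now \eqref{Noether} gives $\nabla_i\mathcal G^{ij}=0$. The second derivatives coming from the last two terms of $\mathcal G$ cancel up to curvature. So
$$\hat g^{il}\nabla_i\nabla_lH^j=\text{terms linear in }H\text{ and }\nabla H\,.$$
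On $\Sigma$ we have $H=0$, hence $\nabla_lH^j=\partial_lt\;\partial_tH^j$. Thus \eqref{constraints} reads
$$0=\mathcal G^{ij}\partial_it=\hat g(\d t,\d t)\,\partial_tH^j\,.$$
The Cauchy data of $H$ vanish, and so $H=0$ near $\Sigma$.
\end{proof}

\section{Unconstrained systems}

\subsection{The local existence for the system \eqref{red}.}
The Lagrangian is, up to a divergence, quadratic in first derivatives. So, with $U=(g,v)$, the system \eqref{red} has in coordinates the form
$$\mathcal R(U)\equiv\cP(U,\partial)U+f(\cdot,U,\partial U)=0\,,$$
where $\cP(U,\xi)$ is a $14\times14$ matrix quadratic in $\xi$. Let $S=\{s_0,s_1,s_2,\tilde s,\hat s\}$, with equal speeds listed once, and put
$$\pi(U,\xi)=\prod_{s\in S}g_s^{ij}\xi_i\xi_j\,.$$

\begin{lemma}\label{L-symbol}
There is a matrix $\cQ(U,\xi)$, smooth in $U$ and a homogeneous polynomial in $\xi$, such that $\cQ\cP=\cP\cQ=\pi\,\mathrm{Id}$.
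\end{lemma}

\begin{proof}
Use an orthonormal frame with time vector $u$, and write $\xi=(\omega,\eta)$. Replace $(\delta g,\delta v)$ by $\delta h$ and $X=(\delta g,\delta u)$. The vector $X$ lies in the 13-dimensional space
$$V=\{\delta g(u,u)+2g(u,\delta u)=0\}\,.$$
Split the aether equation into its parts parallel and orthogonal to $u$. The symbol becomes block diagonal. One block is $\tilde g(\xi,\xi)$, acting on $\delta h$. The other is the symbol $\cP_1:V\to V^*$ of $(E^{ij}+\mathcal G^{ij},2E_j)$. In this representation the symbol does not depend on $U$. The changes of basis can locally be chosen smooth in $U$. So it suffices to show that $\pi\cP_1^{-1}$ is a polynomial.

Let $\cP_0$ be the symbol of $(E^{ij},2E_j)$ and $\sH$ that of $H$. Then $\cP_1=\cP_0$ on $\ker\sH$. Let
$$\sG\zeta=\big(\xi_i\zeta_j+\xi_j\zeta_i\,,\ -(\xi_lu^l)\zeta^j\big)\in V$$
be the symbol of the Lie derivative. It is injective for $\xi\ne0$. Covariance, \eqref{Noether} and the definitions of $H$ and $\mathcal G$ give
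\begin{equation}\label{alg}
\cP_0\sG=0\,,\qquad \sG^*\cP_0=0\,,\qquad \sH\sG=\tilde g(\xi,\xi)\,\mathrm{Id}\,,\qquad \sG^*\cP_1=2\hat g(\xi,\xi)\,\sH\,.
\end{equation}

We first show that $\cP_1$ is invertible at $\xi=(1,0)$. If $\cP_1X=0$, then $\sH X=0$ by \eqref{alg}, and so $\cP_0X=0$. Write $X=X_1+\sG\zeta$, where $X_1$ has $\delta u=0$ and hence $\delta g_{00}=0$. Evaluate \eqref{Lag} on spatially homogeneous perturbations of this kind. The quadratic form of $\cP_0$ on them is a nonzero multiple of
$$(1-c_{13})\sum_{I,J=1}^3\delta g_{IJ}^2-(1+c_2)\Big(\sum_{I=1}^3\delta g_{II}\Big)^2+4c_{14}\sum_{I=1}^3\delta g_{0I}^2\,.$$
It is nondegenerate because $c_{14}(1-c_{13})(2+c_{13}+3c_2)\neq0$. So $X_1=0$, and $\sH X=0$ gives $\zeta=0$. Consequently $\det\cP_1$ has degree exactly 26 in $\omega$.

Next fix a real $\eta\neq0$ and let $\omega=\pm s|\eta|$ with $s\in S$. We claim that $\cP_1$ has corank at least $d(s)$, with $d(s)$ defined as follows.
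\begin{itemize}
\item For $s=\tilde s$, the kernel contains the range of $\sG$. Put $d(\tilde s)=4$.
\item For $s=\hat s$, we have $\sG^*\cP_1=0$. Put $d(\hat s)=4$.
\item For a physical speed $s$, let $d(s)$ be the number of modes in \eqref{speeds} with that speed. They lie in $\ker\cP_0$. They are independent modulo the range of $\sG$, since different spins transform differently under rotations about $\eta$. As $\sH\sG$ is invertible, each has a representative in $\ker\sH$, and this lies in $\ker\cP_1$.
\end{itemize}
At such a root the determinant vanishes to order at least $d(s)$, and the adjugate to order at least $d(s)-1$. Since $2\sum_sd(s)=26$,
$$\det\cP_1=C\prod_{s\in S}(\omega^2-s^2|\eta|^2)^{d(s)}\,,\qquad C\neq0\,.$$
Divide each entry of the adjugate by $\prod_s(\omega^2-s^2|\eta|^2)^{d(s)-1}$, which is monic in $\omega$. The quotient and the remainder are polynomials in $(\omega,\eta)$. The remainder vanishes for all real $\eta\neq0$, hence identically. Cramer's rule finishes the proof.
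\end{proof}

We use the following form of Leray's theorem \cite{Ler}; see also \cite[Appendix IV]{CB09}. Let $\pi(U,\xi)$ be a scalar homogeneous polynomial of degree $N$ in $\xi$ with smooth coefficients. Suppose it is strictly hyperbolic with respect to $\d t$ at the initial values of $U$. Then the system
$$\pi(U,\partial)U=f(\cdot,U,\dots,\partial^{N-1}U)\,,$$
with $f$ and the data $\partial_t^jU|_{t=0}$, $j<N$, smooth, has a smooth solution near $\{t=0\}$. Two solutions with the same data agree near $\{t=0\}$. The statement is local, and $\pi$ may also depend on the point.

\begin{lemma}\label{L-local}
For every initial data set, \eqref{red} has a smooth solution near $\Sigma$ with that 1-jet. Any two such solutions agree near $\Sigma$.
\end{lemma}

\begin{proof}
Local solutions can be glued by uniqueness, so we work in a chart. Each factor of $\pi$ is strictly hyperbolic with respect to $\d t$, since $s\le s_*$. Different factors have no common real zero $\xi\ne0$. So $\pi$ is strictly hyperbolic, of degree $N=2|S|$. By Lemma \ref{L-symbol}, the equation
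\begin{equation}\label{high}
\cQ(U,\partial)\mathcal R(U)=0
\end{equation}
is of Leray's form.

The matrix $\cP(U,\d t)$ is invertible. Hence $\mathcal R(U)=0$ has a unique formal power series solution in $t$ with the given 1-jet. Use its first $N$ coefficients as data for \eqref{high}, and let $U$ be the resulting smooth solution. The formal series also solves \eqref{high}, for which $\Sigma$ is noncharacteristic. It is therefore the Taylor series of $U$, and $\mathcal R(U)$ vanishes to infinite order on $\Sigma$.

Now $\cP(U,\partial)\cQ(U,\partial)\mathcal R=0$ is a homogeneous linear system for $\mathcal R$ with principal part $\pi$. So $\mathcal R=0$ near $\Sigma$. Finally, every solution of \eqref{red} with the given jet solves \eqref{high} with these same data, which gives uniqueness.
\end{proof}

Part (I) of Theorem \ref{Main} follows from Lemmas \ref{L-mult} and \ref{L-local} alone, as shown in Section 5.1. We may therefore use it below.

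\subsection{The spherically symmetric equations.}
Besides \eqref{const1} we use
\begin{equation}\label{const2}
\alpha=c_{14}\,,\qquad m=3\mu+2\neq0\,,\qquad\sigma=(1-c_{13})s_0^2>0\,.
\end{equation}
These satisfy $\sigma m=(2-\alpha)\nu=2\nu-\mu$.

Let $(g,u)$ be $O(3)$-invariant, with area radius $r>0$. Put $e_0=u/s_0$, and let $\omega^0,\omega^1$ be dual to $e_0,e_1$. Then
\begin{equation}\label{metric}
g=-s_0^{-2}(\omega^0)^2+(\omega^1)^2+r^2\d\Omega^2\,,\qquad u=s_0e_0\,.
\end{equation}
Write $\dot f=e_0f$ and $f'=e_1f$. In agreement with Section 1.3, define
\begin{equation}\label{struct}
[e_0,e_1]=ae_0-\kappa e_1\,,\quad \dot r=rk\,,\quad r'=rp\,,\quad K=\kappa+2k\,,\quad b=a/\nu\,.
\end{equation}

The hypersurfaces orthogonal to $u$ have scalar curvature $2(1-r'^2)/r^2-4r''/r$. The forms $(\dot f+\kappa f)\,\omega^0\wedge\omega^1$ and $(f'+af)\,\omega^0\wedge\omega^1$ are exact. By the Gauss-Codazzi equations, the action is therefore, up to boundary terms, a constant multiple of
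$$\int\big[\sigma r^2T+r^2(\alpha a^2+2p^2+4ap)+2\big]\,\omega^0\wedge\omega^1\,,\qquad T=\kappa^2+2k^2-\lambda K^2\,.$$
Since $O(3)$ is compact, \eqref{EA} is equivalent to stationarity under invariant variations \cite{Pa}. These are the variations of $\omega^0,\omega^1$ and $r$. For $\delta\omega^0=f_1\omega^0+f_2\omega^1$ and $\delta\omega^1=f_3\omega^0+f_4\omega^1$ we have
\begin{gather*}
\delta a=f_1'-\dot f_2-\kappa f_2-af_4\,,\qquad \delta\kappa=\dot f_4-f_3'-af_3-\kappa f_1\,,\\
\delta k=-f_1k-f_3p\,,\qquad\delta p=-f_2k-f_4p\,.
\end{gather*}
Introduce
$$P=\kappa-\lambda K\,,\qquad Q=p+\tfrac12\alpha a\,.$$
The variations $f_1,f_3,f_2,f_4$ and $\delta r$ give, in this order,
\begin{align}
Q'&=\tfrac1{2r^2}-\tfrac32p^2-\alpha ap-\tfrac14\alpha a^2-\tfrac14\sigma T\,,\label{E1}\\
P'&=2p(k-\kappa)\,,\label{E2}\\
\dot Q&=k\big((1-\alpha)a-p\big)\,,\label{E3}\\
\sigma(\dot P+KP)&=\tfrac1{r^2}-p^2-2ap-\tfrac12\alpha a^2+\tfrac12\sigma T\,,\label{E4}\\
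0&=\sigma\big[(e_0+k+\kappa)(k-\lambda K)-\tfrac12\kappa P\big]\nonumber\\
&\quad+(p+a)'+(p+a)^2-ap-\tfrac12\alpha a^2\,.\label{E5}
\end{align}
The variations $f_1,f_3$ are those of the form $\sG\zeta$ with $\xi=\omega^0$. So for spherical data the constraints \eqref{constraints} are \eqref{E1} and \eqref{E2}.

All quantities can be expressed through $P,Q,K,b$:
\begin{equation}\label{dict}
\kappa=P+\lambda K\,,\quad k=-\tfrac12(P+\mu K)\,,\quad p=Q-\tfrac12\mu b\,,\quad a=\nu b\,.
\end{equation}
Applying the commutator in \eqref{struct} to $\log r$ gives $\dot p-k'=ak-\kappa p$. In the presence of \eqref{E1}--\eqref{E4}, this identity and \eqref{E5} are respectively equivalent to
\begin{equation}\label{wave}
\dot b=K'-2kb\,,\qquad \dot K=b'+2pb+ab-\tfrac1m(\mu K^2+2\kappa^2+4k^2)\,.
\end{equation}
Equations \eqref{E1}, \eqref{E2} and \eqref{wave} agree with \cite[(A20)--(A23)]{AGG}, where the second fundamental form has the opposite sign.

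We now pass to the spin-0 characteristics. Set
$$L=e_0+e_1\,,\quad\Lb=e_0-e_1\,,\quad w=\tfrac12(K-b)\,,\quad z=\tfrac12(K+b)\,,\quad Y=(r,P,Q)\,.$$
Define
\begin{align*}
F_1&=r\big(Q-\tfrac12P-\mu z\big)\,,\\
F_2&=\tfrac1\sigma(r^{-2}-Q^2)-3QP+\tfrac34P^2-2mQz+3\mu Pz+\mu mz^2\,,\\
F_3&=\tfrac12(r^{-2}-3Q^2)+\tfrac12PQ+\mu Qz-\sigma B\,,\qquad B=\tfrac38P^2+\tfrac m2Pz+\tfrac{\mu m}2z^2\,,\\
G&=Q(z-w)+\gamma w^2-(\nu+1)wz+(\gamma-\mu)z^2-\tfrac12P(w+3z)-\tfrac3{2m}P^2\,,\\
A&=P+(\lambda+\nu)z-2\gamma w\,.
\end{align*}
Let $f^*$ denote the result of substituting $(z,w,-Q)$ for $(w,z,Q)$ in $f$. Put
$$F=(F_1,F_2,F_3)\,,\quad\Fb=(F_1^*,F_2^*,-F_3^*)\,,\quad\Gb=G^*\,,\quad\Ab=A^*\,.$$
Then $A=\kappa+a$ and $\Ab=\kappa-a$. Insert \eqref{dict} in \eqref{struct}, \eqref{E1}--\eqref{E4} and \eqref{wave}, and take sums and differences. The result is
\begin{equation}\label{char}
LY=F\,,\quad\Lb Y=\Fb\,,\quad Lw=G\,,\quad\Lb z=\Gb\,,\quad[L,\Lb]=\Ab L-A\Lb\,.
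\end{equation}
These steps are reversible. So any frame $L,\Lb$ and functions $Y,w,z$ with $r>0$ satisfying \eqref{char} define a solution of \eqref{EA} through \eqref{metric}. Note that $F$ does not contain $w$, and $\Fb$ does not contain $z$.

The system \eqref{char} is overdetermined. Its compatibility is expressed by the following identity between functions of $(Y,w,z)$:
\begin{equation}\label{compat}
\partial_Y\Fb\cdot F+G\,\partial_w\Fb+A\Fb=\partial_YF\cdot\Fb+\Gb\,\partial_zF+\Ab F\,.
\end{equation}
It can be checked by expanding both sides, using $\sigma m=2\nu-\mu$ and $2\gamma=\nu-\lambda$. Here is a proof without computation. On a solution, \eqref{compat} is the last relation of \eqref{char} applied to $Y$. Any values of $(Y,w,z)$ with $r>0$ occur in some solution. Indeed, prescribe $K,b$ on a short interval, solve the ordinary differential equations $r'=rp$, \eqref{E1}, \eqref{E2}, and apply Part (I) on the product of this interval with $S^2$. The development is $O(3)$-invariant by uniqueness.

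\subsection{The unconstrained system in spherical symmetry.}
Label the outgoing characteristics by $x$ and the ingoing ones by $y$, according to their starting points on $\Sigma$. Thus $\Sigma$ is the diagonal, and we work in
$$\Delta=\{(x,y):x_0\le x\le y<\infty\}\,.$$
Introduce $n,\phi,\psi$ by
\begin{equation}\label{frame}
L=\frac2n\,\partial_y\,,\qquad\Lb=-\frac2{\phi^2}\,\partial_x\,,\qquad w=\frac{\psi}{r\phi}\,.
\end{equation}
The commutator relation in \eqref{char} is equivalent to $L\phi=\frac12A\phi$ and $\Lb n=\Ab n$. Put
$$\chi=\tfrac12\big(P+(\lambda+\nu)z\big)\,,\qquad G_0=G|_{w=0}=Qz+(\gamma-\mu)z^2-\tfrac32Pz-\tfrac3{2m}P^2\,.$$
Given $Lr=F_1$ and $L\phi=(\chi-\gamma w)\phi$, the equation $Lw=G$ is equivalent to $L\psi=-\chi\psi+rG_0\phi$. The term $\gamma w^2$ has cancelled.

We drop the equations $\Lb Y=\Fb$ and keep the rest:
\begin{equation}\label{unc}
\left\{\begin{aligned}
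&\partial_yY=\tfrac n2F\,,\qquad
\partial_y\phi=\tfrac n2\big(\chi\phi-\tfrac\gamma r\psi\big)\,,\qquad
\partial_y\psi=\tfrac n2\big(-\chi\psi+rG_0\phi\big)\,,\\
&\partial_xz=-\tfrac12\phi^2\Gb\,,\qquad\partial_xn=-\tfrac12n\,\phi^2\Ab\,.
\end{aligned}\right.
\end{equation}
On the diagonal we take $n=\phi=1$, and take $Y$, $z$ and $\psi=rw$ from the spherical data.

The functions $\Gb,\Ab,\Fb$ have degree at most two in $w$. Hence $\phi^2\Gb$, $\phi^2\Ab$ and $\phi^2\Fb$ are polynomials in $r^{\pm1},P,Q,z,\phi,\psi$. So \eqref{unc} is a semilinear system which is \emph{regular at $\phi=0$}. Picard iteration in its integral form gives a unique smooth solution near any compact part of the diagonal. The solution continues as long as the unknowns stay bounded and $r$ stays away from zero.

\begin{lemma}\label{L-prop}
Consider a smooth solution of \eqref{unc} with $r,n>0$ arising from spherical data, on a region which contains with $(x,y)$ the segment from $(x,x)$ to $(x,y)$. Then
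\begin{equation}\label{defect}
D\equiv\partial_xY+\tfrac12\phi^2\Fb=0\,.
\end{equation}
Hence \eqref{frame} and \eqref{metric} define a solution of \eqref{EA} wherever $\phi>0$.
\end{lemma}

\begin{proof}
On the diagonal $e_1=\partial_x+\partial_y$, so $D=Y'-\frac12(F-\Fb)$. This vanishes by $r'=rp$ and the constraints \eqref{E1}, \eqref{E2}.

Where $\phi\neq0$, the system \eqref{unc} gives
\begin{align*}
\partial_y\partial_xY&=\tfrac n2\,\partial_YF\cdot D-\tfrac14n\phi^2\big(\partial_YF\cdot\Fb+\Gb\,\partial_zF+\Ab F\big)\,,\\
\partial_y\big(\tfrac12\phi^2\Fb\big)&=\tfrac14n\phi^2\big(\partial_Y\Fb\cdot F+G\,\partial_w\Fb+A\Fb\big)\,.
\end{align*}
By \eqref{compat}, $\partial_yD=\frac n2\partial_YF\cdot D$ there.

For fixed $x$, the pair $(\phi,\psi)$ solves a homogeneous linear equation in $y$ with nonzero data. So
\begin{equation}\label{nonzero}
(\phi,\psi)\neq(0,0)\,.
\end{equation}
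If $\gamma\neq0$, the zeros of $\phi(x,\cdot)$ are therefore simple. If $\gamma=0$, there are none. By continuity the linear equation for $D$ holds everywhere, and $D=0$.
\end{proof}

\section{Uniform estimate}

Put $\ell=\ell(x,y)=1+\log(y/x)$. The constants in $\lesssim$ and $O(\cdot)$ depend only on $x_0$ and the couplings. For each fixed $j\ge0$ we have on $\Delta$
\begin{equation}\label{elem}
\ell^j\lesssim\frac yx\,,\qquad\int_x^\infty\frac{\ell(x,y')^j}{y'^2}\,\d y'\lesssim\frac1x\,,\qquad\int_x^y\ell(x',y)^j\,\d x'\lesssim y\,.
\end{equation}

\begin{lemma}\label{L-est}
If $\mathcal N\le\eps$ and $\eps$ is small enough, then \eqref{unc} has a smooth solution on all of $\Delta$, and
\begin{gather}
|n-1|+\Big|\frac{2r}{x+y}-1\Big|+|F_1-1|\lesssim\eps\,,\qquad|rQ-1|\lesssim\frac\eps y\,,\qquad|P|+|z|\lesssim\frac{\eps\ell}{y^2}\,,\label{est1}\\
|\phi-1|\lesssim\frac{\eps\ell}x\,,\qquad|\psi-\Psi(x)|\lesssim\frac{\eps\ell}y+\frac{\eps^2}x\,.\label{est2}
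\end{gather}
Moreover, there is a function $I=1+O(\eps)$ such that
\begin{equation}\label{phi}
I\phi=1+O(\eps)-\Big(\gamma\Psi(x)+O\big(\tfrac{\eps^2}x\big)\Big)\log\frac{x+y}{2x}\,.
\end{equation}
If $\gamma=0$, then $I\phi=1$.
\end{lemma}

\begin{proof}
\underline{The linear problem.} In this step $w,z,b$ denote initial values. Define
$$\Phi_0(x)=-\int_x^\infty b\,,\qquad\underline\Psi(y)=yz(y)+\tfrac12\Phi_0(y)\,,\qquad\Phi(x,y)=\frac2{x+y}\Big(x\Phi_0(x)+\int_x^y\underline\Psi\Big)\,,$$
and note that $\Psi=xw-\frac12\Phi_0$. Put
$$\psi_{\rm lin}=\Psi(x)+\tfrac12\Phi\,,\qquad Z_{\rm lin}=\underline\Psi(y)-\tfrac12\Phi\,.$$
Differentiation gives
\begin{equation}\label{lin}
\partial_y\psi_{\rm lin}=\frac{Z_{\rm lin}}{x+y}\,,\qquad\partial_xZ_{\rm lin}=\frac{\psi_{\rm lin}}{x+y}\,.
\end{equation}
On the diagonal $\psi_{\rm lin}=xw$ and $Z_{\rm lin}=xz$. From \eqref{norm},
\begin{equation}\label{linest}
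|\Phi|+|Z_{\rm lin}|\lesssim\frac{\eps\ell}y\,,\qquad|\Psi|+|\psi_{\rm lin}|\lesssim\frac\eps x\,.
\end{equation}

\underline{Bootstrap assumptions.} Let $Z=rz$ and $\delta=C_0\eps$. The constant $C_0\geq1$ is fixed below, and the implicit constants do not depend on it as long as $\delta$ is small. Suppose that the solution exists on the compact set $\Delta'=\Delta\cap\{y\le y_1,\ y-x\le t_1\}$ and satisfies there
\begin{equation}\label{boot}
\begin{gathered}
|\psi|\le\frac\delta x\,,\qquad|Z|\le\frac{\delta\ell}y\,,\qquad|P|\le\frac{\delta\ell}{y^2}\,,\qquad|rQ-1|\le\frac\delta y\,,\\
|n-1|\le\delta\,,\qquad\Big|\frac{2r}{x+y}-1\Big|\le\delta\,.
\end{gathered}
\end{equation}
Then $r$ is comparable to $y$, and $|z|+|\chi|\lesssim\delta\ell/y^2$. Hence
$$|\partial_y\phi|\lesssim\frac{\delta\ell}{y^2}|\phi|+\frac\delta{xy}\,.$$
By Gronwall's inequality and \eqref{elem},
\begin{equation}\label{bphi}
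|\phi-1|\lesssim\frac{\delta\ell}x\,,\qquad|\phi|\lesssim\ell\,.
\end{equation}

\underline{Estimates of $\psi$ and $Z$.} The leading term of $\frac n2rG_0\phi$ is $\frac{n}{2r}(rQ)\phi Z$. So \eqref{unc}, \eqref{boot} and \eqref{bphi} give
\begin{equation}\label{epsi}
\partial_y\psi=\frac Z{x+y}+O\Big(\frac{\delta^2\ell^2}{y^2}\Big)\,.
\end{equation}
Lemma \ref{L-prop} supplies $\partial_xr$. Together with the equation for $z$ it gives
$$\partial_xZ=\tfrac12\phi\psi\big(Q+(\lambda+\nu)z+\tfrac32P\big)-\frac{\gamma-\mu}{2r}\psi^2+\tfrac12r\phi^2\big(Pz-\gamma z^2+\tfrac3{2m}P^2\big)\,.$$
Here $\frac12\phi Q=\big(1+O(\delta)+O(\delta\ell/x)\big)/(x+y)$. The terms not containing $Q$ are bounded by a constant times
$$\frac{\delta^2\ell^2}{xy^2}+\frac{\delta^2}{x^2y}+\frac{\delta^2\ell^4}{y^3}\lesssim\frac{\delta^2}{x^2y}\,.$$
Therefore
\begin{equation}\label{eZ}
\partial_xZ=\frac\psi{x+y}+O\Big(\frac{\delta^2}{xy}+\frac{\delta^2\ell}{x^2y}\Big)\,.
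\end{equation}

Let $\Theta=\max_{\Delta'}x|\psi-\psi_{\rm lin}|$. On the diagonal, $\psi-\psi_{\rm lin}$ and $Z-Z_{\rm lin}$ are $O(\eps^2/x)$. Subtract \eqref{lin} from \eqref{eZ} and integrate from $(y,y)$ to $(x,y)$. This gives
\begin{equation}\label{dZ}
|Z-Z_{\rm lin}|\le\Theta\,\frac{\log(y/x)}y+C\,\frac{\delta^2\ell}y\,.
\end{equation}
Now subtract \eqref{lin} from \eqref{epsi} and integrate from $(x,x)$ to $(x,y)$. We find
$$\Theta\le C\delta^2+\Theta\int_1^\infty\frac{\log\tau}{\tau(1+\tau)}\,\d\tau=C\delta^2+\frac{\pi^2}{12}\,\Theta\,.$$
Since $\pi^2/12<1$, we get $\Theta\lesssim\delta^2$. Put $\delta_1=\eps+\delta^2$. Then \eqref{linest} and \eqref{dZ} yield
\begin{equation}\label{imp}
|\psi|\lesssim\frac{\delta_1}x\,,\qquad|Z|\lesssim\frac{\delta_1\ell}y\,,\qquad|\psi-\Psi(x)|\lesssim\frac{\eps\ell}y+\frac{\delta^2}x\,.
\end{equation}

\underline{Estimates of $Q$, $P$, $n$ and $r$.} Put $M=r(1-r^2Q^2)/\sigma$. The equations $LY=F$ imply
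\begin{equation}\label{mass}
LM=-\big(\tfrac12P+\mu z\big)M+2r^3QB\,,\qquad L(r^3P)=M-r^3\big(2mQz+\tfrac34P^2-\mu mz^2\big)\,.
\end{equation}
On the diagonal $|M|\lesssim\eps$. By \eqref{boot},
$$|\partial_yM|\lesssim\frac{\delta\ell}{y^2}|M|+\frac{\delta^2\ell^2}{y^2}\,.$$
So $|M|\lesssim\delta_1$, and hence $|rQ-1|\lesssim\delta_1/y$.

By \eqref{mass} and \eqref{imp}, $|\partial_y(r^3P)|\lesssim\delta_1\ell$. On the diagonal $|r^3P|\lesssim\eps x$. So $|P|\lesssim\delta_1\ell/y^2$.

Next,
$$|\partial_x\log n|\lesssim\phi^2(|P|+|z|)+\frac{|\phi\psi|}r\lesssim\delta_1\Big(\frac{\ell^3}{y^2}+\frac\ell{xy}\Big)\,,$$
which gives $|\log n|\lesssim\delta_1\ell^2/y\lesssim\delta_1$.

Finally $F_1=rQ-\frac12rP-\mu Z=1+O(\delta_1)$, so $\partial_yr=\frac12+O(\delta_1)$. Since $r(x,x)=x(1+O(\eps))$, we get $2r/(x+y)=1+O(\delta_1)$.

\underline{Conclusion.} We have recovered \eqref{boot} with $C(\eps+\delta^2)$ in place of $\delta$. Fix $C_0\ge4C$, so large that \eqref{boot} holds strictly on the diagonal. Then take $\eps$ so small that $\delta^2\le\eps$. All bounds in \eqref{boot} improve by a factor of two. By continuity in $t_1$, the solution exists and obeys these bounds on $\Delta\cap\{y\le y_1\}$. Since $y_1$ is arbitrary, \eqref{est1} and \eqref{est2} follow.

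Let $I=\exp\big(-\frac12\int_x^yn\chi\,\d y'\big)$. Then $I=1+O(\eps)$ and
$$\partial_y(I\phi)=-\gamma\,\frac{In\psi}{2r}=-\frac\gamma{x+y}\Big(\Psi(x)+O\big(\tfrac{\eps^2}x\big)+O\big(\tfrac{\eps\ell}y\big)\Big)\,.$$
Integration in $y$ proves \eqref{phi} and the last assertion.
\end{proof}

If $\gamma=0$, then $\phi>0$ on $\Delta$, and Lemma \ref{L-prop} gives a smooth spacetime over all of $\Delta$. This is the regularity statement made after Theorem \ref{Main}.

\section{The proof of Theorem \ref{Main}}

\subsection{The proof of Part (I).}
Pull the data back by a diffeomorphism which agrees with the identity to first order on $\Sigma$ and whose second $t$-derivative there is $\zeta$. This adds $\sG\zeta$, with $\xi=\d t$, to $(\partial_tg,\partial_tu)$. By \eqref{alg} it adds $\tilde g(\d t,\d t)\zeta$ to $H|_\Sigma$. So we may assume $H|_\Sigma=0$. Lemmas \ref{L-local} and \ref{L-mult} give a solution of \eqref{EA} near $\Sigma$. Its restriction to a neighbourhood in which $\Sigma$ is Cauchy is a development.

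Given any development, solve near $\Sigma$ the semilinear wave system
$$\tilde g^{ij}\Big(\nabla_i\nabla_j\varphi^l+\mathring\Gamma^l_{i'j'}(\varphi)\,\partial_i\varphi^{i'}\partial_j\varphi^{j'}\Big)=0$$
for a map $\varphi$ into $\R\times\Sigma$ which agrees with the identity to first order on $\Sigma$. This map is a diffeomorphism near $\Sigma$, and the pushed forward solution has $H=0$. Since $H|_\Sigma=0$ held already, $\varphi$ agrees with the identity to second order on $\Sigma$. So the 1-jet of $(g,u)$ is unchanged. By Lemmas \ref{L-mult} and \ref{L-local}, any two developments are isometric near $\Sigma$, by a map preserving $u$.

We have proved local existence and local geometric uniqueness for data on an arbitrary $g_{s_*}$-spacelike hypersurface. These are the only properties of the field equations used in the construction of the maximal development by Choquet-Bruhat and Geroch \cite{CBG}; see \cite{Sb} for a detailed account. The rest of that construction is causality theory. Applying it to the metric $g_{s_*}$, with all isometries required to preserve $u$, proves Part (I).

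\subsection{The proof of Part (II).}
Take the solution of Lemma \ref{L-est}. By Lemma \ref{L-prop} it defines a smooth solution of \eqref{EA} over the component of $\{\phi>0\}$ containing the diagonal. Choose $C_1$ larger than the constant in the term $O(\eps^2/x)$ of \eqref{phi}. Then \eqref{sign} implies
\begin{equation}\label{neg}
\phi(x_1,y)<0\quad\text{for all large }y\,.
\end{equation}

\underline{The curves reach $\{\phi=0\}$.} By \eqref{frame},
$$X\equiv u+\vartheta e_1=\frac{s_0+\vartheta}n\,\partial_y-\frac{s_0-\vartheta}{\phi^2}\,\partial_x\,.$$
Along an integral curve of $X$ the coordinate $x$ decreases, and
\begin{equation}\label{ode}
\frac{\d y}{\d x}=-\theta\,\frac{\phi^2}n\,,\qquad\theta=\frac{s_0+\vartheta}{s_0-\vartheta}\ge\theta_0\equiv\frac{s_0-1}{s_0+1}>-1\,.
\end{equation}
This equation is regular on all of $\Delta$. Solve it from $(\rho,\rho)$, where $\rho>x_1$, towards smaller $x$. The solution cannot return to the diagonal, where $\phi=n=1$, because $\theta>-1$. It cannot escape to infinity, because $\phi^2\lesssim\ell^2$. So it reaches $x=x_1$.

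If $\theta\ge0$, then $y(x_1)\ge\rho$. If $\theta<0$, then $y\le\rho$ along the curve. Since $\phi^2\le1+C\eps\ell^2/x$ by \eqref{est2}, we then have
$$y(x_1)\ge\big(1-|\theta_0|(1+C\eps)\big)\rho-C\big(1+\log(\rho/x_0)\big)^3\,.$$
Thus, if $\eps_0$ is small, $y(x_1)\to\infty$ as $\rho\to\infty$, uniformly in $\vartheta$. By \eqref{neg} there is $\rho_*$ such that, for $\rho\ge\rho_*$, the curve meets a first zero of $\phi$, at some $x>x_1$.

\underline{Their length is finite.} The flow parameter $\tau$ of $X$ satisfies $\d\tau=\phi^2|\d x|/(s_0-\vartheta)$. So the zero is reached at a finite value $\tau_*$. For $|\vartheta|<1$ the proper time is $\sqrt{1-\vartheta^2}\,\tau_*$.

For $\vartheta=\pm1$ we use
$$\nabla_uu=ae_1\,,\quad\nabla_ue_1=au\,,\quad\nabla_{e_1}u=s_0\kappa e_1\,,\quad\nabla_{e_1}e_1=s_0\kappa u\,.$$
They give $\nabla_XX=(s_0\kappa\pm a)X$, so the curve is a null geodesic. The functions $\phi^2\kappa$ and $\phi^2a$ are smooth on $\Delta$. Hence $\int_0^{\tau_*}|s_0\kappa\pm a|\,\d\tau<\infty$, and the affine length is finite.

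\underline{The curvature blows up.} At a zero of $\phi$ we have $\psi\neq0$ by \eqref{nonzero}. So $|w|\to\infty$ there, while $Y$ and $z$ have finite limits and $r$ stays positive. Thus $|\nabla_iu^i|=s_0|w+z|\to\infty$.

The sectional curvature of a plane tangent to a symmetry sphere is $(1-g(\nabla r,\nabla r))/r^2$, and
$$4g(\nabla r,\nabla r)=4(r'^2-s_0^2\dot r^2)=(1-s_0^2)\big((Lr)^2+(\Lb r)^2\big)-2(1+s_0^2)\,Lr\,\Lb r\,.$$
Here $Lr=1+O(\eps)$ by \eqref{est1}. Since $\mu\neq0$, we have $|\Lb r|=r|Q+\frac12P+\mu w|\to\infty$. So $|g(\nabla r,\nabla r)|\to\infty$, both for $s_0\neq1$ and for $s_0=1$.

\underline{The maximal development.} Let $\mathcal M$ be the maximal development. By Part (I), the action of $O(3)$ extends to isometries of $\mathcal M$ which commute with the flow of $u$. Each flow line meets $\Sigma$ exactly once. So the orbits are spheres, except on the flow line through the centre.

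The hypersurface $\Sigma$ is also Cauchy for $g_{s_0}$. For $q$ on $\Sigma$ or to its future, let $\Sigma(q)$ be the intersection of $\Sigma$ with the $g_{s_0}$-causal past of $q$. By global hyperbolicity, this set is compact and depends continuously on $q$. Let $\mathcal D$ be the relatively open set of those $q$ with $\Sigma(q)\subset\{x>x_0\}$. It does not meet the central flow line.

The two radial spin-0 characteristics through $q\in\mathcal D$, followed backwards, reach $\Sigma$ at points $x(q)\le y(q)$. The set $\Sigma(q)$ lies between the corresponding spheres. As in any globally hyperbolic spacetime of dimension two, these labels are null coordinates on $\mathcal D/O(3)$. Their range contains with each point the characteristic triangle between it and the diagonal. In these coordinates the solution satisfies \eqref{unc} with $\phi>0$. By uniqueness for \eqref{unc}, it coincides with the solution of Lemma \ref{L-est}.

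Let $q(\tau)$ be the integral curve of $X$ in $\mathcal M$ starting from $\rho\ge\rho_*$. Suppose it is defined on $[0,\tau_*]$. As long as it stays in $\mathcal D$, it agrees with the curve studied above, so $\Sigma(q(\tau))\subset\{x\ge x_1\}$. This inclusion passes to limit points, and $x_1>x_0$. Hence the curve cannot reach the boundary of $\mathcal D$. It follows that $q(\tau_*)\in\mathcal D$. But $\phi>0$ on $\mathcal D$ and $\phi=0$ at $\tau_*$, a contradiction.

So the curve is future inextendible in $\mathcal M$ at a parameter at most $\tau_*$, and its length is at most the finite length found above. The choice $\vartheta=-1$ is always allowed and gives incomplete null geodesics. Every development embeds in $\mathcal M$, so it is incomplete as well. Part (II) is proved.

\begin{remark}
The curvature already blows up at the boundary of the spin-0 domain of dependence. Take the characteristic triangle of a point where $\phi<0$, and in it a zero of $\phi$ with $y-x$ minimal. Then $\phi>0$ on the triangle of this zero, except at its vertex. The flow line of $u$ ending at the vertex lies in that triangle.
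\end{remark}

\subsection{The proof of Part (III).}
Put $K=\eps K_0$ and $b=\eps b_0$. By \eqref{dict}, the equations $r'=rp$, \eqref{E1} and \eqref{E2} form a system of ordinary differential equations for $Y$. Near $x=0$ we take the flat solution $Y=(x,0,1/x)$. Choose $x_2$ beyond the supports of $K_0$ and $b_0$. By smooth dependence on $\eps$, the solution exists up to $x_2$ and differs from the flat one by $O(\eps)$ in every $C^j$ norm.

For $x\ge x_2$ we have $w=z=0$, and the system becomes
$$r'=rQ\,,\qquad(r^3P)'=0\,,\qquad M'=\tfrac34r^2r'P^2\,.$$
Its solution is global and is given by
$$\kappa=-2k=P=\frac J{r^3}\,,\qquad r'^2=1-\frac{\sigma M_\infty}r+\frac{\sigma J^2}{4r^4}\,,$$
with constants $J,M_\infty=O(\eps)$. Since $\bar g=\d r^2/r'^2+r^2\d\Omega^2$, this proves \eqref{AF}. It also gives $\mathcal N\le C\eps$ for each fixed $x_0>0$.

The radiation field is $\eps\Psi_0$. Suppose $\gamma\Psi_0(x_1)>0$ for some $x_1>0$, and take $x_0=x_1/2$. For small $\eps$, condition \eqref{sign} holds with $C\eps$ in place of $\eps$. So Part (II) applies. At the first zero of $\phi(x_1,\cdot)$, formula \eqref{phi} gives
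$$\big(\eps\gamma\Psi_0(x_1)+O(\eps^2)\big)\log\frac{x_1+y}{2x_1}=1+O(\eps)\,.$$
Since $r=\frac12(x_1+y)(1+O(\eps))$, this proves \eqref{radius}.

It remains to find $x_1$. The Lagrangian is even in $u$. Reversing time therefore replaces $(K_0,b_0)$ by $(-K_0,b_0)$. The radiation fields for the two time directions are
$$\Psi_0^\pm(x)=\frac12\Big(x(\pm K_0-b_0)+\int_x^\infty b_0\Big)\,.$$
They satisfy
$$\Psi_0^+-\Psi_0^-=xK_0\,,\qquad\Psi_0^++\Psi_0^-=\frac{\d}{\d x}\Big(x\int_x^\infty b_0\Big)\,.$$
In particular $\int_0^\infty(\Psi_0^++\Psi_0^-)\,\d x=0$.

Recall that $\gamma\neq0$. If $\gamma\Psi_0^+\le0$ and $\gamma\Psi_0^-\le0$ everywhere, then both functions vanish identically. This forces $K_0=b_0=0$, which is excluded. So one of $\gamma\Psi_0^\pm$ is positive somewhere. If $K_0=0$, the two functions coincide, and the conclusion holds in both time directions. This completes the proof of Theorem \ref{Main}.

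\end{document}
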